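\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp velocity averaging and the Kakeya conjecture]{Sharp Velocity Averaging for the Kinetic Transport Equation and the Kakeya Maximal Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many derivatives the velocity average of a solution to the kinetic transport equation gains when the solution and the source lie in two different mixed Lebesgue spaces $L^p_{t,x}L^q_v$, with no ordering assumed between the exponents. We give explicit necessary conditions and prove that they are sufficient, apart from boundary cases and one explicit region, which is absent when the two spaces coincide. The proof of sufficiency uses the Kakeya maximal estimate in $\R^{n+1}$, which is classical for $n=1$ and has recently been announced for all $n$. This input cannot be avoided: we show that the sharp averaging lemma is equivalent to the Kakeya maximal conjecture.
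\end{abstract}

\maketitle

\section{Introduction}

Let $u$ solve the kinetic transport (KT) equation
\begin{equation}\label{KT}
 \partial_tu+v\cdot\nabla_xu=F,\qquad (t,x,v)\in\R\times\R^n\times V,\quad V=[-1,1]^n,
\end{equation}
and let $\rho=\int_Vu\,dv$. Write $d=n+1$, $z=(t,x)$ and $L^pL^q=L^p(\R^d_z;L^q(V))$. We want to know for which exponents the estimate
\begin{equation}\label{main}
 [\rho]_{s,r}:=\sup_{h\in\R^d\setminus\{0\}}\frac{\norm{\rho(\cdot+h)-\rho}_{L^r}}{|h|^s}
 \lesssim\norm{u}_{L^{p_0}L^{q_0}}^{1-\theta}\,\norm{F}_{L^{p_1}L^{q_1}}^{\theta}
\end{equation}
holds for all compactly supported solutions, with a constant independent of the support.

The KT equation improves on its data in two ways. Dispersion gives integrability. This is expressed by the Strichartz estimates of Castella and Perthame \cite{CP} and Keel and Tao \cite{KT}, whose range in mixed spaces was investigated by Ovcharov \cite{Ov}; for the endpoint see \cite{BBGL,HT}. Averaging in $v$ gives derivatives. Here we ask about this second effect the question that \cite{Ov} asks about the first.

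Golse, Lions, Perthame and Sentis \cite{GLPS} proved the gain of half a derivative in $L^2$, and DiPerna, Lions and Meyer \cite{DLM} treated $L^p$. Mixed norms with the velocity norm inside were studied by Westdickenberg \cite{We}, Jabin and Vega \cite{JV}, and Ars\'enio and Masmoudi \cite{AM1,AM2}. These papers mostly concern the stationary equation in $\R^d$, which for velocities in a compact set away from the origin reduces to \eqref{KT} by taking one coordinate as time. When $u$ and $F$ lie in the same space, the results of \cite{AM2} are a gain of $1/2$ in $L^2$ from $L^pL^{p'}$ for $2d/(d+1)<p\le2$, and a gain of almost $d/(4(d-1))$ in $L^{4/3}$ from $L^{4/3}L^2$. Ars\'enio and Lerner \cite{AL} found that half a derivative is also gained when $u$ and $F$ lie in dual spaces; see also \cite{JLT}. They asked for which $(p_0,q_0,p_1,q_1,r)$ this maximal gain occurs. They also pointed out that the subject resembles the Bochner--Riesz and restriction problems, but that no definite link was known.

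We give necessary conditions for \eqref{main}, for every $s\in(0,1)$ and all five exponents. Assuming the Kakeya maximal estimate, we prove that they are sufficient up to the boundary and outside one region. We also prove that the resulting averaging lemma implies the Kakeya maximal conjecture.

Section \ref{s:results} states the results and Section \ref{s:remarks} comments on the method. Section \ref{s:lines} contains the geometric lemmas. Section \ref{s:dual} reduces \eqref{main} to a local estimate, which is proved in Section \ref{s:local}. The counterexamples are in Section \ref{s:counter}, the equivalence with the Kakeya conjecture is in Section \ref{s:equal}, and Section \ref{s:open} lists what is left open.

\section{Averaging estimates for the KT equation}\label{s:results}

Let $1\le p_i,q_i,r\le\infty$ and $0<\theta,s<1$. Put $a_i=1/p_i$, $b_i=1/q_i$, $c=1/r$, and
\begin{gather*}
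 a=(1-\theta)a_0+\theta a_1,\qquad b=(1-\theta)b_0+\theta b_1,\qquad e=a-c,\qquad g=1-b-s,\\
 K_0=(1-\theta)(b_0-a_0),\quad \Lambda_0=(1-\theta)a_0,\quad
 K_1=\theta(a_1-b_1),\quad \Lambda_1=\theta(1-a_1).
\end{gather*}

\begin{defn}\label{d:adm}
The exponents are \emph{admissible} if
\begin{equation}\label{c0}
 e\ge0,\qquad s=\theta-de,
\end{equation}
and
\begin{gather}
 s<\tfrac12,\qquad g>e,\label{c1}\\
 \Psi(\nu):=(\Lambda_0-\nu K_0)_++\nu K_1-\Lambda_1+(n-\nu)e>0\quad\text{for }0\le\nu\le n,\label{c2}\\
 2g>K_1-\Lambda_1-(K_0-\Lambda_0)_+.\label{c3}
\end{gather}
They are \emph{exceptional} if $K_0>\Lambda_0>\Lambda_1$ and $2g\le K_1-K_0\Lambda_1/\Lambda_0$.
\end{defn}

Admissible exponents can be exceptional only if all three of the inequalities $p_0>2q_0$, $2/p_1>1+1/q_1$ and $a>\theta$ hold. Under \eqref{c0} we have
\begin{equation}\label{ids}
 b-c=K_0-K_1+e,\qquad c-s=\Lambda_0-\Lambda_1+ne=\Psi(0).
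\end{equation}

Let $\mathcal N_\delta f(z)$ be the supremum of the averages of $|f|$ over tubes of length $1$ and radius $\delta$ centred at $z$. The Nikodym maximal estimate is
\begin{equation}\tag{N}\label{N}
 \norm{\mathcal N_\delta f}_{L^d(\R^d)}\le C_\eps\delta^{-\eps}\norm{f}_{L^d(\R^d)}\qquad(\eps>0,\ 0<\delta<1).
\end{equation}
It is equivalent to the Kakeya maximal conjecture in $\R^d$, see Tao \cite{T}. For $d=2$ it is due to C\'ordoba \cite{C1}. A proof for $d=3$ is given in the preprint \cite{OA1}. For every $d$ it follows, by the implications in \cite{T}, from the local smoothing estimate announced in \cite{OA2}; see also the exposition \cite{XW}. As these preprints are recent, we keep \eqref{N} as an explicit hypothesis.

\begin{thm}\label{t:main}
Let $n\ge1$.
\begin{enumerate}
\item[(i)] If \eqref{main} holds, then \eqref{c0} holds, and \eqref{c1}--\eqref{c3} hold with equality allowed.
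\item[(ii)] Assume \eqref{N}. If the exponents are admissible and not exceptional, then \eqref{main} holds.
\end{enumerate}
\end{thm}

When the two spaces coincide, no exceptional region remains.

\begin{cor}\label{t:equal}
Let $1\le p\le r\le\infty$, $1\le q\le\infty$, $0<s<1$, and put
\[
 e=\frac1p-\frac1r,\qquad \beta=\Big(\frac1p-\frac1{2q}-\frac12\Big)_+,
\]
\[
 s^*=\min\Big\{\frac12,\ \frac1r,\ 1-de,\ \frac1{q'}-e,\ \frac dr-\frac nq,\ \frac{1/q'-de\beta}{1+\beta}\Big\}.
\]
The estimate
\begin{equation}\label{add}
 [\rho]_{s,r}\lesssim\norm u_{L^pL^q}+\norm F_{L^pL^q}
\end{equation}
for compactly supported solutions fails if $s>s^*$. Under \eqref{N} it holds if $s<s^*$.
\end{cor}

\begin{thm}[Equivalence with the Kakeya conjecture]\label{t:kak}
Fix $n$. Suppose that \eqref{add} holds whenever $r=p$ and $0<s<s^*$. Then the Kakeya maximal conjecture holds in $\R^{n+1}$. Consequently this family of estimates, the conclusion of Theorem \ref{t:main}(ii), and \eqref{N} are all equivalent.
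\end{thm}

\begin{rem}
For $r=p$ the optimal gain, when positive, is
\[
 s^*=\min\Big\{\frac12,\ \frac1p,\ \frac1{q'},\ \frac{2p}{p+2q'},\ \frac{n+1}p-\frac nq\Big\}.
\]
The last term matters only for $q<p$, and it is the one that encodes the Kakeya problem. For $q=2$ and $p\le2$ the gain is $1/2$ exactly when $p\ge4/3$. This contains the exponent $p=2d/(d+1)$ predicted in \cite{AM2}.
\end{rem}

\begin{rem}
Here are two consequences for different spaces. If $u\in L^1L^q$ and $F\in L^1L^1$, the threshold for \eqref{main} with $r=1$ is $s=1/(1+q')$. This is a quantitative counterpart of the $L^1$ compactness theorem of Golse and Saint-Raymond \cite{GSR}. If $d/p_0<n/q_0$, then \eqref{c2} at $\nu=n$ shows that no estimate \eqref{main} holds unless $d/p_1-n/q_1\ge1$.
\end{rem}

\begin{rem}
Theorem \ref{t:main}(ii) is unconditional for $n=1$. For $n\ge2$ the proof does not use \eqref{N} when $e=0$ and $d/p_0<n/q_0$.
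\end{rem}

\section{General introductory remarks}\label{s:remarks}

The usual proof of an averaging lemma splits $u$ linearly and estimates one piece through $u$ and the other through $F$. The energy method of \cite{AL} uses both functions at once, but pairs them at the same point. Neither approach uses the following fact. Along a characteristic the solution has to be switched on and then switched off, and by dispersion the source cannot be strongly concentrated at both places.

To use this we write $u$ as a superposition of indicator functions of segments of characteristics, the components of its level sets. Similar Lagrangian representations are used for conservation laws \cite{BBM}. We group the segments by a Whitney decomposition of the pairs of endpoints. This is the decomposition that \cite{KT,F,Ov} apply to the Duhamel integral. Comparing the two ends of a segment is in the spirit of the two-ends arguments for the Kakeya problem \cite{Wo}.

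The estimate \eqref{N} limits how much a family of lines can concentrate, but for $n\ge2$ this is not enough. We also need that lines which carry an oscillating velocity average can concentrate only as much as hyperplanes can. This is the content of Lemma \ref{l:plate}, a localized form of C\'ordoba's angular square function estimate \cite{C2}, whose extension to higher dimensions is due to Di Plinio and Parissis \cite{DP} and Gan and Wu \cite{GW}. The use of the X-ray transform in velocity averaging goes back to \cite{JV}, and the use of dispersion to \cite{GSR,AM1}.

\section{Some properties of lines and plates}\label{s:lines}

A \emph{line} is a pair $\ell=(y,v)\in\R^n\times V$. We write $\ell(t)=(t,y+tv)$ and $d\ell=dy\,dv$, so that $dt\,d\ell=dz\,dv$. Throughout, $\delta\le1$ is a dyadic number and \emph{cubes} are dyadic cubes of side $\delta$ in $\R^d$. We write $X\lessapprox Y$ if $X\le C_\eps\delta^{-\eps}Y$ for every $\eps>0$.

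Let $L$ be a set of lines with $y\in[0,1)^n$. Let $E_0$ be the union of the cubes within distance $C\delta$ of $\{\ell(t):\ell\in L,\ -1\le t\le5\}$, and put
\[
 m=|E_0|\lesssim1,\qquad \mu=|L|/m.
\]
A \emph{shading} of density $\lambda$ consists of a union of cubes $E$ and of sets $Y(\ell)\subset[-1,5]$, $\ell\in L$, with $|Y(\ell)|\sim\lambda$ and $\ell(Y(\ell))\subset E$. Its \emph{concentration} is $M=\lambda m/|E|$. The trivial shading has $E=E_0$ and $\lambda=M=1$.

\begin{lem}\label{l:shade}
Every shading has the following properties.
\begin{enumerate}
\item[(i)] $\mu M\lesssim m$.
\item[(ii)] Under \eqref{N}, $M\lambda^n\lessapprox1$.
\item[(iii)] If two shadings lie in two fixed time intervals at distance $\gtrsim1$, then $\mu M_1M_2\lesssim m$.
\item[(iv)] Let $G\ge0$ satisfy $\int_{Y(\ell)}G(\ell(t),v)\,dt\gtrsim h\lambda$ for all $\ell\in L$. If $p\ge q$, or if $\norm{G(z,\cdot)}_{q}$ is comparable to a constant on $E$, then
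\[
 \norm{G\one_E}_{L^pL^q}\gtrsim h\,\mu^{1/q}m^{1/p}\,\lambda^{1/p}M^{1/q-1/p}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The lines of $L$ through a given point have velocities in a set of measure $\lesssim m$, as one sees by following them for a time $\sim1$. Hence $\lambda|L|\lesssim m|E|$.

(ii) Every point of $E_0$ is the centre of a tube of length $C$ and radius $C\delta$ in which $E$ has density $\gtrsim\lambda$. So $\lambda^dm\lessapprox|E|$.

(iii) The change of variables $(y,v)\mapsto(y+tv,y+t'v)$ has Jacobian $|t-t'|^n$. Integrating in $t$ and $t'$ gives $\lambda_1\lambda_2|L|\lesssim|E_1||E_2|$. This is the dispersive estimate for the KT equation.

(iv) H\"older's inequality gives $h(\lambda|L|)^{1/q}\lesssim\norm{G\one_E}_{L^qL^q}$. Under either hypothesis the right side is $\lesssim|E|^{1/q-1/p}\norm{G\one_E}_{L^pL^q}$.
\end{proof}

For $\delta\le\sigma\lesssim1$ and a large constant $C_0$, define the plate maximal function
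\[
 \cM_\sigma f(z)=\sup_{\mathbf n\in S^n}\frac1{\delta\sigma^n}
 \int_{|z'|\le C_0\sigma,\ |z'\cdot\mathbf n|\le C_0\delta}|f(z+z')|\,dz'.
\]
The next lemma is known \cite{DP}; we include a short proof.

\begin{lem}\label{l:max}
For every $C_0$ we have $\norm{\cM_\sigma f}_2\lesssim\log(2/\delta)\norm f_2$.
\end{lem}

\begin{proof}
By scaling and localization we may take $\sigma=1$, $f\ge0$, and $z$ and $\supp f$ in a ball of radius $O(1)$ about the origin. Choose $\zeta\ge0$ with $\zeta\ge1$ on $[-C_0,C_0]$ and $\hat\zeta\in C_c^\infty(\R)$. Then
\[
 \cM_1f(z)\lesssim\sup_{\mathbf n}\Big|\int\hat\zeta(\delta\varrho)\hat f(\varrho\mathbf n)e^{i\varrho z\cdot\mathbf n}\,d\varrho\Big|.
\]
The range $|\varrho|\le1$ contributes $O(\norm f_2)$. Let $f_j(z,\mathbf n)$ be the part with $|\varrho|\sim2^j$. Plancherel's theorem gives $\norm{\nabla_{\mathbf n}^lf_j}_{L^2(dz\,d\mathbf n)}\lesssim2^{j(l-n/2)}\norm f_2$. The Sobolev inequality
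\[
 \sup_{\mathbf n}|f_j|\lesssim\sum_{l\le n}2^{j(n/2-l)}\norm{\nabla^l_{\mathbf n}f_j}_{L^2(S^n)}
\]
then bounds each of the $O(\log(2/\delta))$ pieces by $\norm f_2$.
\end{proof}

For an interval $W$ write
\[
 X_W\varphi(\ell)=\int_W\varphi(\ell(t))\,dt,\qquad
 \norm\phi_W^2=\sum_{|\alpha|\le3n}\norm{\delta^{|\alpha|}\partial_x^\alpha\phi}_{L^2(W\times\R^n)}^2.
\]

\begin{lem}[The plate lemma]\label{l:plate}
Let $\phi$ be smooth and compactly supported, and let $\varphi=(\delta^2\Delta_x)^n\phi$.
\begin{enumerate}
\item[(a)] $\int|X_W\varphi|^2\,d\ell\lesssim\delta\norm\phi_W^2$.
\item[(b)] Let $|W|\le\sigma$ and $W^*=\{t:\sigma/4\le\dist(t,W)\le4\sigma\}$. Let $E$ be a union of cubes. Suppose that each line in a set $\mathcal L$ has a point $\ell(t)$ with $\dist(t,W)\le4\sigma$ and $\cM_\sigma\one_E(\ell(t))\le\kappa$. Then
\[
 \int_{\mathcal L}|X_W\varphi(\ell)|^2\,|\{t\in W^*:\ell(t)\in E\}|\,d\ell\lesssim\delta\sigma\kappa\norm\phi_W^2.
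\]
\end{enumerate}
\end{lem}

\begin{proof}
Hats denote Fourier transforms in the spatial variable. The transform of $X_W\varphi$ in $y$ is $\int_W\hat\varphi(t,\xi)e^{itv\cdot\xi}dt$. Its square integral over $v\in V$ is $\lesssim|\xi|^{-1}\int_W|\hat\varphi|^2dt$, which gives (a).

For (b) we rescale to $\sigma=1$, which replaces $\delta$ by $\delta/\sigma$, and place $W$ near $t=0$. We split the lines according to the unit cube that contains $y$ and cut off $\phi$ and $E$ accordingly. Thus we may assume that everything takes place in a ball of radius $O(1)$ about the origin. Let $\psi=\one_E\one_{W^*}$. For $z=(t_0,x_0)$ let $V_z$ be the set of velocities of the lines of $\mathcal L$ through $z$. The left side of (b) is
\[
 \int\psi(z)\int_{V_z}\Big|\int_W\varphi(t,x_0+(t-t_0)v)\,dt\Big|^2dv\,dz.
\]

In polar coordinates $\varphi(t,x)=C\int_{S^{n-1}}\varphi^\omega_n(t,x\cdot\omega)\,d\omega$, where for $0\le j\le n$
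\[
 \varphi_j^\omega(t,p)=\int_0^\infty e^{ip\varrho}(i\delta\varrho)^{j-n}\hat\varphi(t,\varrho\omega)\varrho^{n-1}\,d\varrho .
\]
For $t_0\in W^*$ and $p,w\in\R$ put
\[
 P_j^\omega(t_0,p,w)=\int_W(t-t_0)^{j-n}\varphi_j^\omega(t,p+tw)\,dt .
\]
Fix $z$ and let $k_j^\omega(w)=P_j^\omega(t_0,x_0\cdot\omega-t_0w,w)$. Then $k_j^\omega=(\delta\partial_w)^jk_0^\omega$, and the innermost integral above equals $C\int k_n^\omega(v\cdot\omega)\,d\omega$.

Choose $\chi^\omega$ equal to $1$ near the set $V_z\cdot\omega$, supported in its $\delta$-neighbourhood, and with $|\partial^j\chi^\omega|\lesssim\delta^{-j}$. For $v\in V_z$ we may replace $k_n^\omega$ by $f^\omega=(\delta\partial_w)^n(\chi^\omega k_0^\omega)$. Plancherel's theorem in polar coordinates gives
\begin{align*}
 \int_{\R^n}\Big|\int f^\omega(v\cdot\omega)\,d\omega\Big|^2dv
 &\lesssim\iint|\widehat{f^\omega}(\varrho)|^2|\varrho|^{1-n}\,d\varrho\,d\omega\\
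 &\lesssim\delta^{n-1}\sum_{j=0}^n\int\!\!\int_{\supp\chi^\omega}|k_j^\omega(w)|^2\,dw\,d\omega .
\end{align*}

If $w\in\supp\chi^\omega$ and $p=x_0\cdot\omega-t_0w$, then the hyperplane $\{x\cdot\omega=p+tw\}$ stays within $O(\delta)$ of a line of $\mathcal L$ in our ball. Since $E$ is a union of cubes and $C_0$ is large, the integral of $\psi$ over this hyperplane is $\lesssim\kappa$. Now integrate the last display against $\psi(z)\,dz$, integrating first over these hyperplanes. The left side of (b) is therefore
\[
 \lesssim\kappa\,\delta^{n-1}\sum_j\iiint\sup_{t_0\in W^*}|P_j^\omega(t_0,p,w)|^2\,dp\,dw\,d\omega .
\]
We bound the supremum by the $H^1(W^*)$ norm in $t_0$. We then use the identity $\iint|\int f(t,p+tw)dt|^2dp\,dw=C\iint|\hat f(t,\varrho)|^2|\varrho|^{-1}d\varrho\,dt$ and the fact that $|t-t_0|\sim1$. This gives the bound
\[
 \kappa\delta\sum_j\int_W\!\int|\delta\xi|^{2j-n-2}|\hat\varphi(t,\xi)|^2\,d\xi\,dt\lesssim\kappa\delta\norm\phi_W^2. \qedhere
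\]
\end{proof}

\section{Duality and the decomposition into segments}\label{s:dual}

In this section and the next the exponents are admissible and not exceptional, and \eqref{N} is assumed. Write $A=\norm u_{L^{p_0}L^{q_0}}$ and $B=\norm F_{L^{p_1}L^{q_1}}$.

\subsection{Reduction to one frequency}
By the Littlewood--Paley description of $[\,\cdot\,]_{s,r}$ and the scaling relation \eqref{c0}, it suffices to prove $\norm{k*\rho}_r\lesssim A^{1-\theta}B^\theta$ when $\hat k(\tau,\xi)$ is smooth and supported in $1/2\le|(\tau,\xi)|\le2$. All convolutions are in $z$.

Let $\bar u$ and $\bar F$ be the convolutions of $|u|$ and $|F|$ with $(1+|z|)^{-d-1}$. Their norms are $\lesssim A$ and $\lesssim B$, and they change by a bounded factor when $z$ moves by $O(1)$. By H\"older's inequality $\int\bar u^{1-\theta}\bar F^\theta dv$ has $L^{1/a}$ norm $\lesssim A^{1-\theta}B^\theta$. This function varies slowly and $r\ge1/a$, so
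\begin{equation}\label{short}
 \Big\Vert\int_V\min(\bar u,\bar F)\,dv\Big\Vert_r\lesssim A^{1-\theta}B^\theta .
\end{equation}

Split $k=k'+k''$, where $|\tau|\ge2\sqrt n|\xi|$ on $\supp\hat k'$ and $|\xi|\gtrsim1$ on $\supp\hat k''$. On the first set $|\tau+v\cdot\xi|\sim1$. Hence $|k'*u|\lesssim\min(\bar u,\bar F)$, and \eqref{short} applies.

Write $k''=\Delta_x^n\zeta*k_1$, where $k_1$ is a Schwartz function and $\zeta\in C_c^\infty$ is even with $\hat\zeta\ne0$ on $\supp\hat k$. Let $w$ be the real or imaginary part of $\pm k_1*u$. Then
\[
 |w|\lesssim\bar u,\qquad|(\partial_t+v\cdot\nabla_x)w|\lesssim\bar F.
\]
By duality it remains to bound $\iint w_+\varphi\,dv\,dz$ by $A^{1-\theta}B^\theta\norm{\varphi_0}_{r'}$, where $\varphi=\Delta_x^n\zeta*\varphi_0$ and $\varphi_0$ has compact support.

\subsection{Segments}
For almost every line, $w_\ell(t)=w(\ell(t),v)$ is smooth and tends to zero at infinity. A \emph{segment} is a triple consisting of a line $\ell$, a level $h>0$, and a component $S=(t_1,t_2)$ of $\{w_\ell>h\}$. Give the set of segments the measure $d\pi=d\ell\,dh$, with counting measure on the components. Then
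\[
 \iint w_+\varphi\,dv\,dz=\int X_S\varphi(\ell)\,d\pi .
\]
Since $h=w_\ell(t_1)=w_\ell(t_2)$, for any line and any set of times $Y$
\begin{equation}\label{var}
 |\{h:\text{a segment of level $h$ on $\ell$ has an endpoint in }Y\}|\lesssim\int_Y\bar F(\ell(t),v)\,dt .
\end{equation}

Let $\mathcal W(S)$ be the set of maximal dyadic intervals $W$ with $3W\subset S$ and $|W|\ge1$. There are $O(1)$ of each length, and they cover all of $S$ except points within $O(1)$ of its endpoints. By \eqref{var} the uncovered parts of all segments add up to a function that is $\lesssim\min(\bar u,\bar F)$. Their contribution is controlled by \eqref{short}.

Every pair $t_1<t_2$ lies in exactly one product $I\times J$ of dyadic intervals of equal length $T$ which are not adjacent but have adjacent parents. Only $T\ge1$ can occur if $\mathcal W(S)$ is not empty. We sort the segments by $I\times J$, and by the dyadic cube of side $T$ in $\R^n$ that contains the position of $\ell$ at the left end of $I$. Each resulting \emph{cell} lies in a space-time cube of side $O(T)$. For fixed $T$ these cubes have bounded overlap.

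Translate a cell to the origin and rescale by $\delta=1/T$. Now $I=[0,1)$, $J$ is $[2,3)$ or $[3,4)$, and $y\in[0,1)^n$. The intervals in $\mathcal W(S)$ have length at least $\delta$. The majorants $\bar u$ and $\bar F$ change by bounded factors over distances $O(\delta)$, and $\varphi=(\delta^2\Delta_x)^n\zeta_\delta*\varphi_0$ with $\zeta_\delta=\delta^{-d}\zeta(\cdot/\delta)$. Let $\mathcal S$ be the set of segments of the cell and let $Q$ be a large fixed cube.

\begin{prop}[Local estimate]\label{p:local}
There is $\eps_0>0$, depending only on $n$ and the exponents, such that
\[
 \int_{\mathcal S}\sum_{W\in\mathcal W(S)}|X_W\varphi(\ell)|\,d\pi\lesssim
 \delta^{s+\eps_0}\norm{\bar u\one_{2Q}}_{L^{p_0}L^{q_0}}^{1-\theta}
 \norm{\bar F\one_{2Q}}_{L^{p_1}L^{q_1}}^\theta\norm{\varphi_0\one_Q}_{r'}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:main}(ii)]
Undoing the scaling produces the factor $T^{\theta-de}\delta^{s+\eps_0}=T^{-\eps_0}$. For fixed $T$ we sum over the cells by H\"older's inequality, which is possible because $a+1/r'\ge1$. We then sum over dyadic $T\ge1$.
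\end{proof}

\section{Proof of the local estimate}\label{s:local}

Now $A$ and $B$ denote the two local norms in Proposition \ref{p:local}. It is enough to prove the proposition with $\lessapprox$ in place of $\lesssim$. Put
\[
 \mathcal U(z)=\norm{\bar u(z,\cdot)}_{q_0},\qquad\mathcal G(z)=\norm{\bar F(z,\cdot)}_{q_1}.
\]
These functions vary slowly at scale $\delta$, so on $Q$ they are $\lesssim\delta^{-d}A$ and $\lesssim\delta^{-d}B$ respectively.

\subsection{Pigeonholing}
Every segment of $\mathcal S$ contains $[1,2]$. So a given line has at most one segment at each level. The measure $H(\ell)$ of the set of levels that occur on $\ell$ satisfies
\begin{equation}\label{Hb}
 H(\ell)\lesssim\inf_{1\le t\le2}\bar u(\ell(t),v),\qquad H(\ell)\lesssim\int_I\bar F(\ell(t),v)\,dt .
\end{equation}
Hence $\pi(\mathcal S)\lesssim\min(A,B)$, and the left side in Proposition \ref{p:local} is at most $C\delta^{-d}\min(A,B)\norm{\varphi_0\one_Q}_{r'}$. We may therefore assume that $\delta\le1/4$, $A=1$ and $\delta^C\le B\le\delta^{-C}$.

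Sort the cubes by the dyadic size of the average of $|\varphi_0|$ on them. Up to a negligible error, only $O(\log1/\delta)$ classes matter. So we may assume that
\begin{equation}\label{test}
 \varphi=(\delta^2\Delta_x)^n\phi,\qquad|\partial_x^\alpha\phi|\lesssim\delta^{-|\alpha|}\one_E\quad(|\alpha|\le3n),
\end{equation}
where $E$ is a union of cubes, and replace $\norm{\varphi_0\one_Q}_{r'}$ by $|E|^{1-c}$.

At the cost of a logarithm, keep for each segment only the interval $W(S)\in\mathcal W(S)$ that maximizes $|X_W\varphi|$. We now sort the segments by the dyadic sizes of the following quantities, in this order, and keep one class.
\begin{enumerate}
\item[(1)] First, $|X_{W(S)}\varphi(\ell)|\sim\Phi$ and the length of $W(S)$. Also, for $i=1,2$, the sizes $\sigma_i\le\dist(W(S),t_i)<2\sigma_i$ and $\mathcal G(\ell(t_i))\sim\Gamma_i$. Let $E_i$ be the union of the cubes within $C\delta$ of $\{z\in Q:\mathcal G(z)\sim\Gamma_i\}$.
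\item[(2)] For $i=1,2$, the size $\inf_{t\in S_i}\cM_{\sigma_i}\one_{E_i}(\ell(t))\sim\kappa_i$, where $S_i=\{t\in S:|t-t_i|\le3\sigma_i\}$. Note that $S_i\supset W(S)$, $|S_i|\sim\sigma_i$ and $\delta^d\lesssim\kappa_i\lesssim1$.
\item[(3)] The measure of the set of levels that remain on $\ell$, which we take to lie in $[H,2H)$. We then discard the levels below $H/2$. At least half of the measure remains, and now $\bar u\gtrsim H$ within $O(\delta)$ of every remaining segment.
\item[(4)] The size $|Y_i(\ell)|\sim\lambda_i$, where $Y_i(\ell)$ is the $\delta/2$-neighbourhood of the set of remaining endpoints $t_i$ on $\ell$. Finally, a number $\Gamma_0$ such that $\mathcal U(\ell(t))\sim\Gamma_0$ on a subset of $[1,2]$ of measure $\gtrapprox1$.
\end{enumerate}

Each label needs only $O(\log1/\delta)$ values. Indeed, by \eqref{var} and \eqref{Hb}, the segments for which $\Phi$, $\Gamma_i$ or $H$ is below $\delta^{C_1}$, or for which $\mathcal U<\delta^{C_1}$ on half of $[1,2]$, contribute $O(\delta^{C_1-C})$. Lines with $H>\delta^{-C_1}$ are also negligible for large $C_1$. This is because \eqref{Hb} gives $\norm{H(\cdot)}_{L^{q_i}(d\ell)}\lesssim\delta^{-C}$ for $i=0,1$, and one of the $q_i$ exceeds $1$ since $b<1$.

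Let $L$ be the set of remaining lines, and define $E_0$, $m$, $\mu$ as in Section \ref{s:lines}. It suffices to prove
\begin{equation}\label{goal}
 H\Phi|L|\lessapprox\delta^{s+\eps_0}A^{1-\theta}B^\theta|E|^{1-c}.
\end{equation}

\subsection{The geometric inequalities}
Put
\[
 \cA=\frac A{H\mu^{b_0}m^{a_0}},\qquad\cB=\frac B{H\mu^{b_1}m^{a_1}}.
\]
Then $\cA\gtrapprox1$. If $p_0\ge q_0$, this is Lemma \ref{l:shade}(iv) for the shading $Y(\ell)=[1,2]$ in $E_0$. If $p_0<q_0$, apply parts (iv) and (ii) to the shading on which $\mathcal U\sim\Gamma_0$.

The pairs $(Y_i,E_i)$ are shadings of density $\lambda_i$; let $M_i$ be their concentrations. The two ends play symmetric roles, so we may assume $M_1\le M_2$. Lemma \ref{l:shade}(iii) gives $\mu M_1^2\lesssim m$. By \eqref{var} we have $\int_{Y_1(\ell)}\bar F\gtrsim H$. Lemma \ref{l:shade}(iv), applied to this shading and to the trivial one, gives
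\begin{equation}\label{Bb}
 \cB^{-\theta}\lesssim\lambda_1^{\Lambda_1}M_1^{K_1},\qquad\text{and}\qquad\cB\gtrsim1\ \text{ if }K_1\le0 .
\end{equation}

Let $E_4$ be the union of the cubes within $C\delta$ of the sets $\ell(S_1)$. It carries a shading of density $\lambda_4=\sigma_1$ and concentration $M_4=\lambda_4m/|E_4|$. By step (2) and Lemma \ref{l:max}, used with a larger $C_0$,
\begin{equation}\label{E4}
 |E_4|\lessapprox\kappa_1^{-2}|E_1|.
\end{equation}

Multiply $\phi$ by a cutoff at scale $\delta$ which is supported in $E_4$ and equals $1$ near all the sets $\ell(W(S))$. This does not change $X_{W(S)}\varphi$, and \eqref{test} now holds with $E_3=E\cap E_4$. Put
\[
 m_3=|E_3|,\qquad\eta=\frac{\Phi^2|L|}{\delta m_3}.
\]
The intervals $W(S)$ are dyadic and have the same length, so $\sum_W\norm\phi_W^2\lesssim m_3$. Lemma \ref{l:plate}(a) gives $\eta\lesssim1$.

On each line, $Y_1(\ell)$ is covered by the sets $W(S)^*$, formed with $\sigma=\sigma_1$. Apply Lemma \ref{l:plate}(b) to $E_1$ and to the lines that have a remaining segment with $W(S)=W$, and sum over $W$. This gives $\Phi^2\lambda_1|L|\lesssim\delta\sigma_1\kappa_1m_3$, that is, $\kappa_1\gtrsim\lambda_1\eta/\lambda_4$. Together with \eqref{E4} we obtain
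\begin{equation}\label{P}
 M_1\lambda_1\eta^2\lessapprox M_4\lambda_4 .
\end{equation}

Each line of $L$ spends a time $\gtrsim\Phi$ in $E_3$, inside one of its remaining segments. This gives a shading of density $\Phi$ and concentration $\Phi m/m_3$. Define
\[
 M_3=\max\{\Phi m/m_3,\ M_4,\ 1\},\qquad\lambda_3=M_3m_3/m\ge\Phi .
\]
Since $E_3\subset E_4\subset E_0$, in each of the three cases $M_3$ is the concentration of a shading of density $\gtrsim\lambda_3$ on which $\bar u\gtrsim H$. Lemma \ref{l:shade} therefore gives
\begin{equation}\label{Mm}
 \mu M_3\lesssim m,\qquad\mu M_1^2\lesssim m,
\end{equation}
and, for $j=1,3,4$,
\begin{equation}\label{Mj}
 \lambda_j\lesssim1,\qquad M_j\lambda_j^n\lessapprox1,\qquad
 \lambda_j^{\Lambda_0}M_j^{K_0}\lesssim\cA^{1-\theta}\ \text{ if }K_0>0 .
\end{equation}

\subsection{The exponents}
Fix $g_0\in[g/2,g)$ so close to $g$ that \eqref{c1}, \eqref{c3} and non-exceptionality remain true with $g_0$ in place of $g$. Let $s'=s+\eps_0$, where $0<\eps_0\le\min(\frac12-s,\,g-g_0)$ will be chosen small. Since $\Phi\le\lambda_3$, we have $\eta\delta\le\lambda_3\mu M_3$. Hence
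\begin{align*}
 H\Phi|L|\,|E|^{c-1}&\le H(\eta\delta)^{1/2}|L|^{1/2}m_3^{c-1/2}\\
 &\le H\mu^bm^a\,(\eta\delta)^{s'}\lambda_3^{c-s'}M_3^{b-c}(\mu M_3)^{g-\eps_0}m^{-e}.
\end{align*}
For every $\gamma\in[0,g_0]$, the bounds \eqref{Mm}, $g_0>e$ and $m\lesssim1$ give
\[
 (\mu M_3)^{g-\eps_0}m^{-e}\lesssim(M_3/M_1^2)^\gamma.
\]
So \eqref{goal} follows if, for some such $\gamma$,
\begin{equation}\label{Z}
 Z:=\eta^s\lambda_3^{c-s}M_3^{b-c+\gamma}M_1^{-2\gamma}\lessapprox\lambda_3^{\eps_0}\cA^{1-\theta}\cB^\theta .
\end{equation}

\emph{Case 1: $\Lambda_0\ge nK_0$ and $nK_1\le\Lambda_1$.} By \eqref{Bb} and \eqref{Mj}, $\cB\gtrapprox1$. Take $\gamma=0$. By \eqref{ids}, $\Psi(n)=c-s-n(b-c)$. Since $1\le M_3\lessapprox\lambda_3^{-n}$, we get $Z\lessapprox\lambda_3^{\min(\Psi(0),\Psi(n))}$, and \eqref{Z} follows from \eqref{c2}.

\medskip
In the two remaining cases we choose $\nu_0\in[0,n]$ and $\alpha\gtrapprox1$ such that $M_j\lambda_j^{\nu_0}\lessapprox\alpha$ for $j=1,3,4$. We also choose $k_0,k_1\ge0$ such that
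\begin{gather}
 \nu_0k_0+nk_1=\Lambda_1,\qquad D:=K_1-k_0-k_1>0,\label{k1}\\
 D-2g_0\le D_*:=(\nu_0-1)_+k_0+(n-1)k_1.\label{k2}
\end{gather}
If $\nu_0\ge1$, then \eqref{k2} reads $2g_0\ge K_1-\Lambda_1$. This is \eqref{c3}, because $K_0\le\Lambda_0$ will hold whenever $\nu_0\ge1$.

\emph{Case 2: $\Lambda_0\ge nK_0$ and $nK_1>\Lambda_1$.} Take $\nu_0=n$, $\alpha=1$, $k_0=0$ and $k_1=\Lambda_1/n$.

\emph{Case 3: $\Lambda_0<nK_0$.} Take $\nu_0=\Lambda_0/K_0<n$ and $\alpha^{K_0}=\cA^{1-\theta}$. Consider the pairs $(k_0,k_1)\in[0,K_0]\times[0,e]$ with $\nu_0k_0+nk_1=\Lambda_1$. They form a segment, which is not empty because $\Psi(0)>0$.

At the end of the segment where $k_0$ is smallest we have $D>0$. Indeed, if $\Lambda_1\le ne$, then $k_0=0$ there and $nD=\Psi(n)$. Otherwise $k_1=e$ there and $\nu_0D=\Psi(\nu_0)$. If $\nu_0\ge1$ we take this pair.

If $\nu_0<1$, then \eqref{k2} reads $2g_0\ge K_1-\Lambda_1-(1-\nu_0)k_0$. Look at the other end of the segment. If $\Lambda_0\le\Lambda_1$, then $k_0=K_0$ there and the inequality is \eqref{c3}. If $\Lambda_0>\Lambda_1$, then $k_0=\Lambda_1/\nu_0$ there and the inequality holds because the exponents are not exceptional. If $D>0$ at this end, we take this pair. If not, continuity gives a pair with $0<D\le2g_0$, and that pair satisfies \eqref{k2}.

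\emph{Conclusion in Cases 2 and 3.} Put $\gamma=\min(g_0,D/2)>0$ and $D'=D-2\gamma$. By \eqref{k2}, $D'=\vartheta D_*$ for some $\vartheta\in[0,1]$, and we take $\vartheta=0$ if $D'=0$.

Let $(\nu,\alpha_\nu)$ be either $(\nu_0,\alpha)$ or $(n,1)$. We know that $\lambda_1^\nu\lessapprox\alpha_\nu/M_1$. If $\nu\ge1$, then \eqref{P}, $M_4\lambda_4^\nu\lessapprox\alpha_\nu$ and $M_4\le M_3$ also give
\[
 \lambda_1^\nu\lessapprox\frac{\alpha_\nu}{M_1}\,\eta^{-2\nu}\Big(\frac{M_3}{M_1}\Big)^{\nu-1}.
\]
When $\nu\ge1$ we use the geometric mean of the two bounds, with weight $\vartheta$ on the second. When $\nu<1$ we use only the first. Raising the results to the powers $k_0$ and $k_1$ and multiplying, we obtain
\[
 \lambda_1^{\Lambda_1}\lessapprox\alpha^{k_0}M_1^{-k_0-k_1}\eta^{-2k}(M_3/M_1)^{D'},
 \qquad 0\le k\le\min(\Lambda_1,\ D'+k_0+k_1).
\]
If $D'=0$, then $k=0$. If $D'>0$, then $\gamma=g_0$, and
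\[
 2k\le\Lambda_1+K_1-2g_0=\theta(1-b_1)-2g_0\le1-b-g=s.
\]
In both cases $\eta^{s-2k}\lesssim1$. By \eqref{Bb} and \eqref{ids},
\[
 Z\cB^{-\theta}\lessapprox\alpha^{k_0}\Pi,\qquad\Pi=\lambda_3^{c-s}M_3^{K_0+e-k_0-k_1-\gamma}.
\]

In Case 2 we have $K_0+e-k_1\le(c-s)/n$, so $\Pi\lessapprox M_3^{-\gamma}$. In Case 3,
\[
 \Pi=(\lambda_3^{\nu_0}M_3)^{K_0-k_0}(\lambda_3^nM_3)^{e-k_1}M_3^{-\gamma}\lessapprox\alpha^{K_0-k_0}M_3^{-\gamma}.
\]
In both cases we also have $\Pi\le\lambda_3^{c-s}M_3^2$, with $c-s>0$. Take a geometric mean of the two bounds for $\Pi$ with a small weight on the last one. Since $M_3\ge1$ and $\cA,\alpha\gtrapprox1$, this gives $\alpha^{k_0}\Pi\lessapprox\cA^{1-\theta}\lambda_3^{\eps_0}$ for small $\eps_0$. This proves \eqref{Z}, and with it Proposition \ref{p:local}. \qed

\section{Counterexamples}\label{s:counter}

We prove Theorem \ref{t:main}(i). The arguments also apply when $\theta=1$. Dilation in $z$ forces $s=\theta-de$, and sums of distant translates of one solution force $e\ge0$.

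Every example below has the form $u=\psi(t)u_0(x-tv,v)$, so that $F=\psi'(t)u_0(x-tv,v)$. Unless we say otherwise, $\psi$ and $\zeta$ are nonnegative bump functions supported in the unit ball and equal to $1$ on the ball of radius $1/2$. An example with $n=1$ gives one in any dimension after multiplication by $\zeta(x'-tv')$, where $x'$ and $v'$ are the remaining variables. We write $\Delta_h\rho=\rho(\cdot+h)-\rho$ and let $\delta\to0$.

\subsection{A plate and a chirp}
Let $n=1$ and $u_0=\zeta(y/\delta)\one_{|v|\le\delta}$. Then $A\sim\delta^{a_0+b_0}$, $B\sim\delta^{a_1+b_1}$, and $\norm{\Delta_h\rho}_r\gtrsim\delta^{1+c}$ for $h=(0,5\delta)$. Hence $g\ge e$.

Next let $u_0=\zeta(y)\zeta(v)e^{i(y+v^2/2)/\delta}$, so that $A,B\sim1$. Near the origin, stationary phase gives $\rho=C\delta^{1/2}e^{i(x-t^2/2)/\delta}+O(\delta^{3/2})$. Taking $h=(0,\pi\delta)$ we get $s\le1/2$.

\subsection{A lattice of bushes}
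Let $0\le\nu\le n$ and $\varrho=10n\,\delta^{1-\nu/n}$. Put
\[
 u_0=\sum_{k\in\mathbb Z^n,\ |\varrho k|\le1}\zeta\big((y-\varrho k)/\delta\big).
\]
There are $\sim\delta^{\nu-n}$ terms. Write $\tau=|t|+\delta$. If $\tau\le\varrho$, then $u(t)$ lives on a set of $x$ of measure $\lesssim\delta^{\nu-n}\tau^n$, and for each $x$ on a set of $v$ of measure $\lesssim(\delta/\tau)^n$. If $\tau\gtrsim\varrho$, the set of $v$ has measure $\lesssim\delta^\nu$. Summing over dyadic $\tau$ gives
\[
 A\lessapprox\delta^{(\nu+1)a_0}+\delta^{\nu b_0},\qquad B\lesssim\delta^{\nu b_1}.
\]
For $|t|\ll\delta$ the function $\rho$ is a sum of well separated bumps of height $\sim1$ and width $\delta$. So $\norm{\Delta_h\rho}_r\gtrsim\delta^{(\nu+1)c}$ for a suitable $|h|\sim\delta$. Therefore
\[
 s\le(\nu+1)c-\theta\nu b_1-(1-\theta)\min\{(\nu+1)a_0,\ \nu b_0\}.
\]
By \eqref{ids} this is $\Psi(\nu)\ge0$.

\subsection{Concentration at both ends}
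Let $n=1$ and $\delta=\lambda^2$. Describe a line by its positions $y_0=x-tv$ and $y_1=x+(1-t)v$ at times $0$ and $1$. Let $\mathcal C$ be the union of the intervals $[2j\lambda,2j\lambda+\lambda^2/2]$, $0\le j\le1/(4\lambda)$. Take $\psi$ supported in $[0,1]$ and equal to $1$ on $[\lambda,1-\lambda]$, with $|\psi'|\lesssim1/\lambda$. Put
\[
 u=\psi(t)\,\one_{\mathcal C}(y_0)\,\one_{[0,\lambda]}(y_1)\,e^{iy_1/\lambda^2}.
\]
Write $\tau=\lambda+\min(t,1-t)$. At time $t$ the solution lives on a set of $x$ of measure $\lesssim\tau$, and for each $x$ on a set of $v$ of measure $\lesssim\lambda^2/\tau$. The source is supported where $\tau\sim\lambda$. Hence
\[
 A\lessapprox\max_{\lambda\le\tau\le1}\tau^{2a_0}(\lambda^2/\tau)^{b_0}=\lambda^{2b_0-(b_0-2a_0)_+},\qquad B\lesssim\lambda^{2a_1+b_1-1}.
\]

Let $1/4\le t\le1/2$ and $x\in2j\lambda(1-t)+[\lambda^2,t\lambda]$. Only the $j$-th interval of $\mathcal C$ contributes to $\rho(t,x)$, and all of it does. The phase varies by at most $3/2$ across that interval. So $\rho=c_j(t)e^{ix/(t\lambda^2)}$ with $|c_j(t)|\sim\lambda^2$. These points form a set of measure $\sim1$, and $|e^{i/t}-1|\ge1$ for such $t$. Thus $\norm{\Delta_h\rho}_r\gtrsim\lambda^2$ for $h=(0,\lambda^2)$. It follows that
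\[
 2\ge2s+(1-\theta)\big(2b_0-(b_0-2a_0)_+\big)+\theta(2a_1+b_1-1),
\]
which is \eqref{c3} with equality allowed. \qed

\section{Equal spaces and the Kakeya conjecture}\label{s:equal}

\begin{proof}[Proof of Corollary \ref{t:equal}]
Put $\theta=s+de$. By dilation, \eqref{add} is equivalent to
\[
 [\rho]_{s,r}\lesssim\sigma^\theta A+\sigma^{\theta-1}B\qquad\text{for all }\sigma>0.
\]
This forces $\theta\le1$, and it is then equivalent to \eqref{main} with $a_i=a=1/p$ and $b_i=b=1/q$.

If $da<nb$, then $\Psi(n)=\theta(da-nb-1)<0$. So \eqref{add} fails for every $s>0$, and in this case $s^*<0$.

If $da\ge nb$, then $\Lambda_0\ge nK_0$ and $\Lambda_0\ge K_0$, so the exponents are not exceptional. Now $\Psi(\nu)=c-s-\nu(b-c)$, and \eqref{c2} says that $s<c$ and $s<dc-nb$. Given $g>e$, condition \eqref{c3} says that $g>(s+de)\beta$. Together with \eqref{c1} and $\theta<1$, these conditions amount to $s<s^*$. The corollary follows from Theorem \ref{t:main}.
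\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kak}]
Consider $N$ tubes
\[
 T_j=\{|t|\le1,\ |x-y_j-tv_j|\le\delta\},
\]
where $|y_j|\le1$ and the $v_j\in\frac12V$ are $\delta$-separated. In its standard dual form, the Kakeya maximal conjecture asserts that
\begin{equation}\label{kak}
 \Big\Vert\sum_j\one_{T_j}\Big\Vert_{d/n}\lessapprox(N\delta^n)^{n/d}.
\end{equation}

Fix a small $\eps>0$ and define $q$ and $p=r$ by $b=1-2\eps$ and $da=nb+\eps$. Then $s^*=\eps$ and $p>d/n$. Take $s=\eps-\eps^2$ and $\varrho=\delta^{3d/\eps}$. With $\psi$ as in Section \ref{s:counter}, put
\[
 u=\psi(t)\sum_j\one\{|x-tv-\varrho y_j|\le2\varrho\delta\}\,\one\{|v-v_j|<\delta/2\}.
\]
Thus we shrink the given tubes by the factor $\varrho$ and continue their lines to unit length. Note that $0\le u\le1$.

The part of $u$ with $|t|\le\varrho/\delta$ is supported in $|z|\lesssim\varrho/\delta$. Its $L^pL^q$ norm is $\lesssim(\varrho/\delta)^{da}$, and by the choice of $\varrho$ this is at most $\delta^{na}(\varrho\delta)^{nb}$. For $|t|\ge\varrho/\delta$ the $j$-th term is supported in $|x-tv_j|\lesssim|t|\delta$. These sets have bounded overlap and total measure $\lesssim N\delta^n|t|^n$. On each of them $u$ lives on a set of $v$ of measure $\lesssim(\varrho\delta/|t|)^n$. Since $da>nb$, we obtain
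\[
 \norm u_{L^pL^q}+\norm F_{L^pL^q}\lesssim(N\delta^n)^a(\varrho\delta)^{nb}.
\]

On the other hand $\rho\gtrsim\delta^n\sum_j\one_{\varrho T_j}$, and for $|t|\le\varrho$ the function $\rho$ is supported in $|x|\lesssim\varrho$. A spatial translation by $C\varrho$ therefore gives
\[
 [\rho]_{s,p}\gtrsim\varrho^{da-s}\delta^n\Big\Vert\sum_j\one_{T_j}\Big\Vert_p .
\]
By \eqref{add},
\[
 \Big\Vert\sum_j\one_{T_j}\Big\Vert_p\lesssim\varrho^{-\eps^2}\delta^{-2n\eps}(N\delta^n)^{1/p}=\delta^{-(3d+2n)\eps}(N\delta^n)^{1/p}.
\]
The tubes cover a set of measure $\lesssim N\delta^n$, and $\eps$ is arbitrary. So H\"older's inequality gives \eqref{kak}.

By \cite{T}, \eqref{kak} implies \eqref{N}. The other implications are Theorem \ref{t:main}(ii) and the proof of Corollary \ref{t:equal}.
\end{proof}

\section{Remaining unresolved estimates}\label{s:open}

The following cases are not decided here.
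\begin{enumerate}
\item The exponents that are admissible and exceptional. For them we have neither a proof of \eqref{main} nor a counterexample.
\item The boundary cases, in which $\theta=1$ or equality holds in one of \eqref{c1}--\eqref{c3}. Some of them are known to hold \cite{GLPS,AM2,AL}.
\item Estimates with different exponents in $t$ and $x$, as in \cite{Ov}, and estimates with velocity derivatives in the source. In the second case \eqref{var} is no longer available.
\end{enumerate}

\end{document}
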